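# The critical universality classes of nonintersecting Brownian bridges

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider nonintersecting Brownian bridges with arbitrary starting and target points, and magnify the neighborhood of any point of space–time. We show that the derivative of any limit kernel under spatial translation has rank at most two.

We then classify the limits which are integrable, in the sense of Its, Izergin, Korepin and Slavnov, and which are not band-limited. Up to terms of finite rank there are three families: the Airy kernel with a factor of wanderer type, the Pearcey kernel and the tacnode kernel. Integrability is automatic when the number of distinct endpoints stays bounded. No choice of endpoints leads to an extended quintic kernel, or to one of higher degree.

**Contents**

1. Introduction
2. The kernel as a function of the endpoints
3. The translation derivative has rank at most two
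4. Differential equations for integrable limits
5. Oscillating solutions and exclusion of the quintic kernel
6. Limits to the Airy and Pearcey kernels
7. Limit to the tacnode kernel

## 1. Introduction

Consider $N$ Brownian bridges on the time interval $[-T,T]$, with starting points $a_1\ge\dots\ge a_N$ and target points $b_1\ge\dots\ge b_N$, conditioned not to meet. For space–time points $p=(s,x)$ and $q=(t,y)$, put
$$g(p,q)=\frac{\mathbf 1(t>s)}{\sqrt{2\pi(t-s)}}\,e^{-(y-x)^2/2(t-s)},\qquad e_z(p)=e^{zx-z^2s/2}.$$
Identify $a_i$ with $(-T,a_i)$ and $b_j$ with $(T,b_j)$. By the Karlin–McGregor formula, the paths form a determinantal process with extended kernel (see [2, Section 3])
$$K_n=P_n-g,\qquad P_n(p,q)=\sum_{i,j=1}^N g(p,b_j)\,[G^{-1}]_{ji}\,g(a_i,q),\qquad G_{ij}=g(a_i,b_j).\tag{1.1}$$
The index $n$ labels a sequence of such models. The numbers $N,T,a_i,b_j$ may depend on $n$ in any way.

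The known critical limits of (1.1) were found one at a time. The Airy process [20] appears at an edge, and the Pearcey process [21] at a cusp. Adler, Ferrari and van Moerbeke [2] showed that a few wanderers multiply the Airy integrand by a rational function, and that many wanderers create two cusps. For the moment when the cusps touch, they proposed a kernel with a quintic exponent. That situation was later found to be governed by the tacnode kernel [3, 12, 14, 17]. The Pearcey and tacnode kernels also have perturbations of wanderer type [1, 8].

This leaves the question whether other endpoints, or finer tunings, give further classes. The question is also suggested by dimer models on polygonal domains. There Astala, Duse, Prause and Zhong [6] showed that cusps and tacnodes are the only interior singularities of the frozen boundary, and conjectured a finite list of local processes. On the microscopic level, Aggarwal and Huang [4] characterized the Airy line ensemble among Brownian Gibbs ensembles with a parabolic top curve. Here we assume nothing about a limit shape or a top curve.

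Call $K=P-g$ a **local limit** if

- $T\to\infty$ and $P_n\to P$ locally uniformly on $\mathbb R^4$;
- $P(t,\cdot\,;t,\cdot)$ has rank at least two for every $t$.

The second condition holds whenever two particles are present with positive probability.

A magnification of a model on a fixed time interval consists of a shift, a shear and a Brownian rescaling, and it leads to an interval $[-T_-,T_+]$ with $T_\pm\to\infty$. The map $(t,x)\mapsto(t,x)/(1+\gamma t)$, with $2\gamma=1/T_--1/T_+$, preserves Brownian bridges, makes the interval symmetric and tends to the identity. So the definition covers all these scalings.

To a local limit we attach the smooth kernels
$$A=(\partial_x+\partial_y)K,\qquad B=(x-s\partial_x-y-t\partial_y)K.\tag{1.2}$$
Both operators annihilate $g$. The first result needs no further hypothesis.

**Theorem 1.1.** *For every local limit, $A$ has rank at most two. That is, $A(p,q)=\psi_1(p)\phi_1(q)+\psi_2(p)\phi_2(q)$ for some functions $\psi_i,\phi_i$.*

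The rank is zero for the sine kernel and one for the Airy and Pearcey kernels. For the tacnode kernel, a rank two formula was found by Delvaux [11], by explicit computation.

At $s=t=0$ one has $B=(x-y)K$. Following [16], we therefore call $K$ **integrable** if $B$ has finite rank. We call $K$ **band-limited** at time $t$ if, after subtraction of a function of finite rank, $P(t,x;t,y)$ is of exponential type in $x$ or in $y$. This is the case for the sine kernel. We call $K$ **critical** if it is band-limited at no time.

We now write down the three families. Below, $L$ is large, and the integrals (1.3) and (1.5) converge for $s\ll0\ll t$. After adding $g$, they extend to entire functions.

*Airy kernels.* Let $S$ be a real cubic with positive leading coefficient. Let $R\not\equiv0$ be real and meromorphic at infinity, with $R'/R$ rational. Put
$$K^{\mathcal A}=\frac1{(2\pi i)^2}\int_{L+i\mathbb R}dz\int_{-L+i\mathbb R}dw\ \frac{R(w)e^{S(w)}}{R(z)e^{S(z)}}\ \frac{e_z(p)}{e_w(q)}\ \frac1{w-z}.\tag{1.3}$$

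*Pearcey kernels.* Let $S$ be a real quartic with negative leading coefficient. Let $\Gamma_\times$ consist of the two wedges through $0$, from $e^{-3\pi i/4}\infty$ to $e^{3\pi i/4}\infty$ and from $e^{\pi i/4}\infty$ to $e^{-\pi i/4}\infty$. Put
$$K^{\mathcal P}=-g+\frac1{(2\pi i)^2}\int_{\Gamma_\times}dz\int_{i\mathbb R}dw\ \frac{e^{S(w)}}{e^{S(z)}}\ \frac{e_z(p)}{e_w(q)}\ \frac1{w-z}.\tag{1.4}$$

*Tacnode kernels.* Let $S_1,S_2$ be real cubics with negative and positive leading coefficient, respectively. There is an entire $2\times2$ matrix $\Psi=(\Psi_1,\Psi_2)$ such that
$$(\Psi_1+\Psi_2,\Psi_2),\qquad(\Psi_1,\Psi_2),\qquad(\Psi_1,\Psi_1+\Psi_2)$$
equal $(I+O(1/w))\operatorname{diag}(e^{S_1},e^{S_2})$ for $|\arg w|$ in $[0,\frac\pi3]$, $[\frac\pi3,\frac{2\pi}3]$ and $[\frac{2\pi}3,\pi]$, respectively. Up to a scalar factor, a constant diagonal factor and an affine change of variable, $\Psi$ is the Flaschka–Newell matrix of the Hastings–McLeod solution of Painlevé II. That matrix exists for every real value of the Painlevé variable; see [15] and [19, Section 1.1]. Put
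$$K^{\mathcal T}=\frac1{(2\pi i)^2}\int_{L+i\mathbb R}dz\int_{-L+i\mathbb R}dw\ (-1,1)\Psi(z)^{-1}\Psi(w)\binom11\ \frac{e_z(p)}{e_w(q)}\ \frac1{w-z}.\tag{1.5}$$
The representation of the tacnode kernel by double integrals of this kind is due to Liechty and Wang [19].

**Theorem 1.2 (Classification).** *Let $K$ be an integrable critical local limit. Then, possibly after reflecting space or reversing time, $K$ is the sum of a kernel of finite rank and one of the kernels $K^{\mathcal A}$, $K^{\mathcal P}$, $K^{\mathcal T}$.*

By the Christoffel–Darboux formula of Daems and Kuijlaars [10], the rank of $B_n$ is at most the number of distinct endpoints. This gives the following statement, which covers the model of [2].

**Corollary 1.3.** *Suppose that the number of distinct starting and target points stays bounded. Then the conclusion of Theorem 1.2 holds for every critical local limit, whatever the positions and multiplicities of these points.*

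For a double integral of the form (1.4), with any polynomial $S$ and any contours, $A$ is a product of two single integrals. The next result therefore excludes the time-extended quintic kernel and its higher analogues, for arbitrary endpoints.

**Theorem 1.4.** *Let $S$ be a real polynomial of degree at least five. No local limit has*
$$A(p,q)=\int e^{-S(z)}e_z(p)\,dz\ \int e^{S(w)}e_w(q)^{-1}dw\ \not\equiv0,$$
*where the integrals run over linear combinations of contours joining directions of decay.*

**Remark 1.5.** A rational $R$ gives the kernels of [2, 7], which are finite rank perturbations of the Airy kernel. The factor $R=e^{c/w}$ also occurs, as a limit of rational ones [7, 13], so $R$ cannot be left out.

**Remark 1.6.** We do not determine which factors $R$ and which terms of finite rank occur. Theorem 1.2 does not treat band-limited limits, nor nonintegrable ones, such as those of [13] with infinitely many different wanderers. Theorem 1.1 applies to them too.

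The proofs rest on Sturm's theory of zeros and on total positivity [5, 18]. Moving one endpoint changes $K_n$ by a term of rank one. A translation moves all endpoints at unit speed, whereas a shear moves the two sides at speeds $\pm T$. Both have a bounded effect, and the signs allow cancellation only at the top and at the bottom. This gives Theorem 1.1. For integrable limits, the factors of $A$ solve differential equations, and their zeros never collide. This determines the degree of the equations and their Stokes data.

## 2. The kernel as a function of the endpoints

In this section we differentiate $K_n$ with respect to one endpoint and find the signs of the result. After a small perturbation, which does not affect the limit, the endpoints on each side are distinct.

A *forward solution* is a real solution of $\partial_t\chi=\frac12\chi''$, and a *backward solution* solves $\partial_s\chi=-\frac12\chi''$. Primes and Wronskians $W$ refer to the space variable. The operators
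$$w=-\partial_y,\quad X=y+t\partial_y\qquad\text{and}\qquad z=\partial_x,\quad X^*=x-s\partial_x$$
preserve forward and backward solutions, respectively. Thus $A=(z-w)K$ and $B=(X^*-X)K$. Time reversal exchanges the two kinds of solutions, so we state most facts for one kind only. Write $\|\chi\|_q=|(\chi(q),\chi'(q))|$.

We use two classical facts [5, 18]. Zeros are counted with multiplicity.

- **(Z1)** If a forward solution does not vanish on the sides $y=\text{const}$ of a rectangle, then its number of zeros is nonincreasing in $t$. This number changes exactly at multiple zeros, and it drops by at least $2k$ at a zero of order $\ge2k$. For finite sums of heat kernels and their derivatives, the same holds on half-lines and on $\mathbb R$.
- **(Z2)** A combination of $m$ Gaussians of equal variance, possibly confluent, has at most $m-1$ zeros. Adding a source $\sum_{i\le j}c_i\delta^{(i)}$ at one point raises the number of zeros by at most $j+2$, and by at most $2$ if $j=1$.

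Applying (Z1) in small rectangles gives a third fact.

- **(Z3)** A locally uniform limit of solutions with at most $k$ multiple zeros has at most $k$ multiple zeros, outside the time slices on which it vanishes identically.

Let $\mathcal W$ be the span of the functions $g(a_i,\cdot)$. We define the **boundary functions** $\phi_\theta$ as follows.

- For a target $b_j$, the function $\phi_{b_j}\in\mathcal W$ vanishes at all other targets.
- For a point $a$ of the line $t=-T$, the function $\phi_a\in\mathcal W+\mathbb Rg(a,\cdot)$ vanishes at all targets. If $a$ is one of the $a_i$, replace $g(a,\cdot)$ by $\partial_ag(a,\cdot)$.

We normalize $\phi_\theta$ to be positive for large $y$, with $\|\phi_\theta\|_0=1$. Time reversal defines backward solutions $\psi_\theta$. Order the labels by $b_1\prec\dots\prec b_N$, followed by the points $a$ in increasing order.

**Lemma 2.1.** *If $\theta_1\prec\dots\prec\theta_m$ and $m$ is even, then $W(\phi_{\theta_1},\dots,\phi_{\theta_m})>0$ for $|t|<T$. For endpoints, the same holds for the $\psi_\theta$ in the reverse order.*

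*Proof.* Suppose $r$ of the labels are targets. A nontrivial combination of the $\phi_{\theta_i}$ has at most $N+m-r-1$ zeros at any time, and at least $N-r$ at time $T$. By (Z1) it has no zero of order $m$ in $|t|<T$. So the Wronskian does not vanish there.

To find its sign, we show that it is positive at $(T,y)$ for $y>b_1$, by induction on $m$ (even or odd). Let $\chi=\sum c_i\phi_{\theta_i}$, where the $c_i$ are the cofactors of the last row. Then $(-1)^{m-i}c_i>0$. The function $\chi(T,\cdot)$ vanishes at $N-r$ targets and to order $m-1$ at $y$, so it has no other zeros. Hence the Wronskian $\chi^{(m-1)}(T,y)$ has the sign of $\chi$ at $+\infty$.

If $\theta_1=b_j$, then $\chi(T,b_j)$ has sign $(-1)^{m-1}(-1)^{j-1}$, and there are $(m-1)+(j-1)$ zeros above $b_j$. So $\chi$ is positive at $+\infty$. If no label is a target, apply Descartes' rule of signs. For both $\chi$ and $\phi_{\theta_m}$, the sign at $+\infty$ is that of the coefficient of the extra Gaussian at $\theta_m$, multiplied by $(-1)^{\#\{i:a_i>\theta_m\}}$. Since $c_m>0$, the claim follows. ∎

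Write $[\theta,k]=[k,\theta]=\phi_\theta\wedge\phi_k$ for $\theta\prec k$. By Lemma 2.1,
$$W([\theta,k],[\theta',k'])\le0\ \text{ if the two pairs alternate in the order }\prec,\quad\text{and }\ge0\text{ otherwise}.\tag{2.1}$$
By $[a_i,a_i]$ we mean a normalized limit of $[a_i,a]$ as $a\to a_i$, and we set $[b_j,b_j]=0$.

From now on $\theta$ and $k$ run over the $2N$ endpoints. Put $\epsilon_\theta=1$ for targets and $\epsilon_\theta=-1$ for starting points. Call $u_\theta=\epsilon_\theta\theta/T$ the *velocity* of $\theta$.

**Lemma 2.2.** (i) *There are $m_\theta\ge0$ with $\partial_\theta K_n=m_\theta\,\psi_\theta\otimes\phi_\theta$, and*
$$A_n=-\sum_\theta m_\theta\,\psi_\theta\otimes\phi_\theta,\qquad B_n=T\sum_\theta\epsilon_\theta m_\theta\,\psi_\theta\otimes\phi_\theta.\tag{2.2}$$

(ii) *Let $\chi=\phi_\theta$ and $\epsilon=\pm1$. Then $\chi\wedge(w\chi-\epsilon X\chi/T)$ is a nonnegative combination of the $[\theta,k]$ with $\epsilon_k=\epsilon$.*

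(iii) *There are $\nu_k\ge0$ such that*
$$(w-u_\theta)\chi+\epsilon_\theta X\chi/T=\epsilon_\theta\sum_{k:\ \epsilon_k=-\epsilon_\theta}\nu_k\phi_k.\tag{2.3}$$

*Proof.* (i) Write $P_n=\sum_i h_i\otimes g(a_i,\cdot)$. Then $h_i(a_l)=\delta_{il}$, so $h_i$ is a multiple of $\psi_{a_i}$, and $\partial_{a_i}h_l=-h_l'(a_i)h_i$. Therefore
$$\partial_{a_i}P_n=h_i\otimes\Big(\partial_ag(a_i,\cdot)-\sum_lh_l'(a_i)g(a_l,\cdot)\Big).$$
The second factor vanishes at the targets, because $P_n(p,b_j)=g(p,b_j)$ does not depend on $a_i$. So it is a multiple of $\phi_{a_i}$. Targets are treated by time reversal.

Raising an endpoint raises all paths stochastically [9, Section 2]. Differentiating the mean number of paths above $y$ at time $0$ gives
$$\rho_\theta(y):=m_\theta\int_y^\infty(\psi_\theta\phi_\theta)(0,x)\,dx\ge0.\tag{2.4}$$
Taking $y$ large shows $m_\theta\ge0$.

Translating all points leaves $K_n$ unchanged. The shear $x\mapsto x+vt$ of all points multiplies it by $e^{v(x-y)-v^2(t-s)/2}$. Differentiating these two symmetries gives (2.2).

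(ii) The same symmetries give $\sum_k\partial_k\chi\equiv w\chi$ and $T\sum_k\epsilon_k\partial_k\chi\equiv-X\chi$, modulo $\chi$. By definition, $\chi\wedge\partial_k\chi$ is a multiple of $[\theta,k]$. It remains to find its sign at one point.

If $k=b_j\ne\theta$, then $\partial_k\chi=-\chi'$ at $b_j$, so $W(\chi,\partial_k\chi)=\chi'^2>0$ there. If $k=a_i$, take $y=a_i$ and $t\downarrow-T$. The leading term of $W(\chi,\partial_k\chi)$ is then a square times $W(g,\partial_ag)>0$, or a square times $W(\partial_ag,\partial_a^2g)>0$ when $k=\theta$.

(iii) If $\theta=a_i$, then $(X-Tw-a_i)\chi\in\mathcal W$, which is the span of the $\phi_{b_j}$. If $\theta=b_j$, then $(X+Tw-b_j)\chi$ vanishes at all targets, and so lies in the span of the $\phi_{a_i}$. The signs follow from (ii). ∎

Adding the two cases of (ii), we see that boundary functions and their limits satisfy **Laguerre's inequality**
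$$\chi'^2-\chi\chi''\ge0.\tag{2.5}$$

## 3. The translation derivative has rank at most two

The proof of Theorem 1.1 needs an inequality of Harnack type, uniform in the endpoints.

**Lemma 3.1.** *For each compact $D\subset\mathbb R^2$ there is $C$ such that, for large $n$,*
$$\sup_D|\chi|\le C\|\chi\|_0$$
*for every $\chi$ in the span of any two $\psi_\theta$. Nonzero limits of such functions have no multiple zeros. The same holds for the $\phi_\theta$.*

*Proof.* Fix $s_0$. The analytic function $P(s_0,\cdot\,;s_0,\cdot)$ has rank at least two, so $PP_{xy}-P_xP_y\neq0$ at some $(x_0,y_0)$ with $x_0\ne y_0$. Hence the same determinant for $K(s,x_0;t,y_0)$ is nonzero for all $s,t$ in an open interval $J\ni s_0$.

Let $o=(s,x_0)$ with $s\in J$, and let $p_*$ be a point whose time lies in $J\setminus\{s\}$. We claim that $|\chi|\le C\|\chi\|_o$ near $p_*$.

By Lemma 2.1, on the span of two $\psi_\theta$ the value at a point $p_n$ equals a functional $\ell_n\chi=c_n\chi(o)+c_n'\chi'(o)$. If the claim fails, we may choose $p_n\to p_*$ and the two labels so that $|\ell_n|\to\infty$ and $\ell_n/|\ell_n|\to\ell$. Consider
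$$k_n(q)=K_n(p_n,q)-\ell_nK_n(\cdot,q),$$
and suppose that $r$ of the two labels are starting points.

At early times $k_n$ is a combination of $N-r$ Gaussians, so it has at most $N-r-1$ zeros. (The zero function counts as having $-1$ zeros.) At time $T$ it vanishes at all targets. It vanishes doubly at the $2-r$ chosen ones, because $\partial_yK_n(\cdot,b_j)$ is a multiple of $\psi_{b_j}$. So its number of zeros must rise by at least three. By (Z2) it rises by at most two at $o$.

Away from $o$ and $p_*$, the function $k_n/|\ell_n|$ converges with its derivatives to $k=-\ell K(\cdot,q)$. The function $k$ is smooth near $p_*$. By the choice of $J$, it does not vanish identically on the time slice of $p_*$. Choose a small rectangle around $p_*$ such that $k\neq0$ on its sides and $k$ has only simple zeros at its initial and final times.

By (Z1), $k$ has no more zeros at the final time than at the initial time, so the same holds for $k_n$. Outside the rectangle, (Z1) applies to $k_n$ itself. Thus the number of zeros does not rise at $p_n$. This contradiction proves the claim.

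Using a second base point and interior estimates, we control every compact subset of $J\times\mathbb R$ by $\|\chi\|_o$. Overlapping intervals $J$ then give every compact subset of $\mathbb R^2$. Each time slice contains a possible base point, so a nonzero limit vanishes on no slice. By (Z3) it has no multiple zero. Compactness now allows us to replace $o$ by the origin. ∎

Let $\alpha_\theta\in[0,\pi)$ be the counterclockwise angle from $(\phi_{b_1},\phi_{b_1}')(0)$ to $(\phi_\theta,\phi_\theta')(0)$. Let $\beta_\theta\in[0,\pi)$ be the corresponding clockwise angle for the $\psi_\theta$. Both increase with the order $\prec$. Put $\alpha_*=\alpha_{b_N}$ and $\beta_*=\beta_{b_N}$; these angles separate the targets from the starting points.

Pass to a subsequence along which $\alpha_*$ and $\beta_*$ converge, and
$$\phi_{b_1}\to\phi_1,\qquad\phi_{b_N}\to\phi_2,\qquad\psi_{b_1}\to\psi_1,\qquad\psi_{b_N}\to\psi_2.$$
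By Lemma 3.1, boundary functions whose angles have the same limit modulo $\pi$ have the same limit up to sign. The next proposition contains Theorem 1.1.

**Proposition 3.2.** *One of the following holds.*

(i) *$A=-\psi\otimes\phi$, and at least one of the two factors is a limit of boundary functions.*

(ii) *$A=-m_1\psi_1\otimes\phi_1-m_2\psi_2\otimes\phi_2$ with $m_1,m_2>0$, and the limits of $\alpha_*,\beta_*$ lie in $(0,\pi)$.*

*Proof.* The functions $(\psi_\theta\phi_\theta)(0,\cdot)$ form a precompact family whose limits are analytic and nonzero. Hence (2.4) gives $\int_0^1\rho_\theta\ge c\,m_\theta$, with $c>0$ uniform. Since $\sum_\theta\rho_\theta(y)=P_n(0,y;0,y)$, we get $\sum m_\theta\le C$.

Since $B_n$ is bounded, (2.2) gives, for either sign $\epsilon$,
$$A=-2\lim\sum_{\epsilon_\theta=\epsilon}m_\theta\,\psi_\theta\otimes\phi_\theta.$$
If $\alpha_*$ tends to $0$ or $\pi$, then all $\phi_\theta$ of one side have a common limit, and (i) holds. The same argument applies to $\beta_*$.

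Otherwise, apply $W(\psi_{b_N},\cdot)\otimes W(\phi_{b_1},\cdot)$ to $B_n$ at the origin. On $\psi_\theta\otimes\phi_\theta$ this functional equals $\sin(\beta_*-\beta_\theta)\sin\alpha_\theta$, which has the sign $\epsilon_\theta$. Exchanging $b_1$ and $b_N$ gives a second such functional. So
$$\sum_\theta m_\theta\Big(\sin\alpha_\theta\,|\sin(\beta_\theta-\beta_*)|+\sin\beta_\theta\,|\sin(\alpha_\theta-\alpha_*)|\Big)\le\frac CT.$$
On the targets, the mass therefore concentrates at $(\alpha,\beta)=(0,0)$ and $(\alpha_*,\beta_*)$. This gives (ii), or (i) if one of the two limiting masses vanishes. ∎

## 4. Differential equations for integrable limits

We now turn the finite rank of $B$ into differential equations. These are the Laplace duals of the usual Lax equations of an integrable kernel; for the tacnode, this duality is the subject of [19]. From (1.2),
$$(z-w)B=(X^*-X)A,\qquad(x-sw-X)K=B+sA.\tag{4.1}$$

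An *exponential polynomial* is a forward solution annihilated by a nonzero polynomial in $w$. It is a finite sum of terms $h(q)/e_f(q)$ with $h$ a polynomial, and the numbers $f\in\mathbb C$ are its *exponents*.

The equation $(w-f)\chi=\phi$ can always be solved, by integrating the closed form $e_f\,(\phi\,dy+\frac12(\phi'-f\phi)\,dt)$. So forward solutions modulo exponential polynomials form a vector space over $\mathbb R(w)$. We write $\equiv$ for equality in this space, and we call solutions **free** if they are linearly independent in it. Note that $Xw-wX=1$. The same terms apply to backward solutions.

**Lemma 4.1.** *Let $A=-\sum_{i=1}^r\psi_i\otimes\phi_i$, with the $\psi_i$ free and the $\phi_i$ free. Let $B$ have finite rank and satisfy (4.1). Write $\vec\psi$ for the row of the $\psi_i$ and $\vec\phi$ for the column of the $\phi_i$. Then there is a real rational $r\times r$ matrix $Q$ with*
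$$X\vec\phi\equiv Q(w)\vec\phi,\qquad X^*\vec\psi\equiv\vec\psi\,Q(z),\qquad B\equiv-\vec\psi\ \frac{Q(z)-Q(w)}{z-w}\ \vec\phi.\tag{4.2}$$
*Moreover, $B(p,\cdot)$ belongs to the space $M$ of solutions which are $\equiv$ to rational combinations of the $\phi_i$.*

*Proof.* Extend the $\psi_i$ and the $\phi_i$ to bases. Expand $B\equiv\sum B_{ij}(z,w)\psi_i\otimes\phi_j$, and for indices at most $r$ expand $X^*\psi_j\equiv\sum_i Q_{ij}(z)\psi_i$ and $X\phi_i\equiv\sum_j\tilde Q_{ij}(w)\phi_j$. Then (4.1) reads
$$(z-w)B_{ij}=\mathbf 1(i\le r)\,\tilde Q_{ij}(w)-\mathbf 1(j\le r)\,Q_{ij}(z).$$
Since $B_{ij}\in\mathbb R(z)\otimes\mathbb R(w)$, we may set $z=w$. This gives (4.2).

Now reduce only the right factors, modulo $M$. Then $(z-w)B=0$. If $B$ were nonzero in this quotient, its right factors would span a finite-dimensional $w$-invariant space. A vector space over $\mathbb R(w)$ has no such subspace. ∎

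At $s=t$, equation (4.1) reads $(x-y)P=B+tA$. So if $K$ is critical,
$$\text{at no time are all elements of }M\text{ of exponential type.}\tag{4.3}$$

Fix an integer $d\ge2$ and some distinct nonzero real numbers $c$, called *branches*. There will be either one branch, or two branches of opposite sign with $d=2$. Consider a forward solution $\chi$, to which a combination of space derivatives of one function $g(p,\cdot)$ may be added. We call it **admissible** if the following hold.

- **(a)** Its smooth part is entire, and is bounded by $\exp(C\lambda^{d+1})$ for complex $|t|\le\lambda^{d-1}$, $|y|\le\lambda^d$, $\lambda\ge1$.
- **(b)** It is annihilated by an operator $\sum_jL_j(w)X^j$ with polynomial coefficients. As $w\to\infty$, each root $X$ of the symbol is either asymptotic to $cw^d$, with each branch used at most once, or of the form $\tau w+O(1)$ with $\tau$ real.
- **(c)** It has finitely many multiple zeros, outside the slices where it vanishes identically.

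Suppose that all roots in (b) are of the first kind. Then the highest derivative has a constant coefficient. So the vector of space derivatives of $\chi$ solves linear systems in $y$ and in $t$ with polynomial coefficients. If the $j$th derivative is divided by $\lambda^j$, these coefficients are $O(\lambda)$ and $O(\lambda^2)$, respectively. In this case (a) follows from (b).

Call $K(p,\cdot)$ a *row* and $K(\cdot,q)$ a *column*. Let $\mathcal C_p$ be the span of the functions $\partial_x^jK(p,\cdot)$, $j\ge0$.

**Lemma 4.2.** *Suppose that the right factors of $A$ and $B$ lie in a space $M$ which is stable under $w$ and $X$, and whose elements satisfy (a) and (b). Then the elements of $\mathcal C_p$ satisfy (a) and (b). For any local limit, they satisfy (c).*

*Proof.* The function $P(p;s,y)=(B+sA)/(x-y)$ is entire in $y$, of order at most $1+1/d$ and finite type. The Taylor series in $t$ extends it to a solution $\tilde P$ satisfying (a). By analyticity, $\tilde P$ solves the second equation of (4.1). So on each side of $t=s$, the difference $P-\tilde P$ is a multiple of $|t-s|^{-1/2}e^{-(y-x)^2/2(t-s)}$. It is locally bounded, hence zero.

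An element of $\mathcal C_p$ equals $U(w)K(p,\cdot)$ modulo $M$, for a polynomial $U$. The operator $U(w)(X-x+sw)-U'(w)$ maps it into $M$. This proves (a) and (b).

For finite $n$, an element of $\mathcal C_p$ starts with at most $N-1$ zeros, gains a bounded number at $p$, and ends with at least $N$. So (c) follows from (Z1) and (Z3). ∎

We shall use the classical theory of irregular singular points [22]. At fixed $t$, as $y\to\infty$ in a narrow sector, an admissible function is a combination of solutions of three kinds:

- *Fast modes*, of the form $\exp(-\int f\,dy)$ with $f\sim(y/c)^{1/d}$. There are $d$ of them for each branch.
- *Slow modes*, which grow or decay at most exponentially, at a rate bounded independently of $t$.
- *Gaussian modes*, which by (a) are absent wherever they grow.

For $d=2$, the two fast modes of a branch are real on the half-line $cy>0$. On $cy<0$ they are complex conjugate, with modulus
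$$\exp\big((t/2c+O(1))\,y\big),\tag{4.4}$$
where the bound on $O(1)$ does not depend on $t$.

## 5. Oscillating solutions and exclusion of the quintic kernel

The aim of this section is to show that an admissible function which oscillates somewhere far from the origin must oscillate along a whole arc of directions. This limits $d$, and it forces decay along the way. A *sinusoid* with exponent $f\notin\mathbb R$ is a function $\operatorname{Re}(\gamma/e_f)$ with $\gamma\ne0$.

**Lemma 5.1.** *An exponential polynomial $\chi$ without multiple zeros either has only real exponents or is a sinusoid.*

*Proof.* Let $\vartheta=\arg(\chi'+i\chi)$, a continuous function on $\mathbb R^2$. On a segment of length $l$, either $\chi$ vanishes identically or it has $O(1+l)$ zeros. So $\vartheta$ varies by $O(1+l)$ there.

Finitely many rays divide the plane into sectors, in each of which one pair of exponents $f,\bar f$ dominates, with $\operatorname{Im}f\ge0$. In such a sector,
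$$\vartheta(q)=\operatorname{Im}(fy-f^2t/2)+o(|q|).$$
If $f\ne f'$ belong to adjacent sectors, then $fy-f^2t/2$ and $f'y-f'^2t/2$ have equal real and imaginary parts on the common ray. Thus $2y=(f+f')t$ there, and both exponents are real.

Suppose that $\chi$ has a nonreal exponent. One with the largest imaginary part dominates for $y=t\operatorname{Re}f$, $t\to-\infty$. It therefore dominates in all sectors. Any other pair would beat it in some direction, so there is no other pair, and $\chi=\operatorname{Re}(h/e_f)$.

The top homogeneous part of $h$ is a multiple of $(y-ft)^k$. So $\vartheta$ changes by $\pm2\pi k$ around a large circle, which forces $k=0$. ∎

Let $\lambda=\lambda_n\to\infty$ and $\Lambda=\lambda^{d+1}$. Suppose $(t_n/\lambda^{d-1},y_n/\lambda^d)\to(\hat t,\hat y)\neq0$. The *blow-up* of $\chi$ at $(t_n,y_n)$ is
$$\chi_n(\sigma,\eta)=\chi(t_n+\sigma/\lambda^2,\ y_n+\eta/\lambda),$$
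and its *amplitude* is its maximum modulus on the unit square.

**Lemma 5.2.** *Let $\chi$ be admissible, with amplitudes at least $e^{-C\Lambda}$. Then the blow-ups, divided by their amplitudes, converge along a subsequence to an exponential polynomial without multiple zeros. The limit is annihilated by*
$$w^m\prod(\hat y-\hat tw-cw^d),\tag{5.1}$$
*where $m$ is fixed, the product runs over the roots in (b), and $c=0$ for those of the second kind.*

*Proof.* After rescaling, the operator in (b) tends to (5.1). Its order may drop in the limit, so compactness needs an argument. We use a weighted maximum, in the manner of Wiman–Valiron theory.

For small $\varepsilon$, we have $|\chi_n|\le e^{C\Lambda}$ for real $|\sigma|\le\varepsilon\Lambda$ and complex $|\eta|\le\varepsilon\Lambda$. Let $(\sigma_n,\eta_n)$ maximize $|\chi_n|e^{-L|\eta|-L^2|\sigma|}$ on this set. Then $L|\eta_n|+L^2|\sigma_n|\le C'\Lambda$. So moving the center to this point changes $\hat y$ by $O(1/L)$ and $\hat t$ by $O(1/L^2)$.

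For large fixed $L$, the polynomial (5.1) at the new center has no root with $L/2\le|w|\le L$. Indeed, the roots coming from the branches stay bounded. The root $\hat y/\hat t$ stays bounded if the original $\hat t$ is nonzero, and it is at least of order $L^2$ otherwise.

Recentered at $(\sigma_n,\eta_n)$ and normalized to equal $1$ there, the functions are bounded by $e^{L|\eta|+L^2|\sigma|}$. A limit is an exponential polynomial with exponents of modulus at most $L$, hence at most $L/2$. If $\eta_n$ or $\sigma_n$ were unbounded, this limit would decay like $e^{-Lr}$ along a complex ray in $\eta$, or like $e^{-L^2r}$ along a ray in $\sigma$. Both are impossible.

So $(\sigma_n,\eta_n)$ is bounded, which gives compactness. The absence of multiple zeros follows from (c) and (Z3). ∎

For a branch $c$ and $\operatorname{Im}f>0$, let $q(f)=(t,y)$ be the real solution of
$$y=tf+cf^d.$$
We say that $\chi$ **oscillates** on this branch if its normalized blow-ups at $q(f)$, with $\lambda=|f|$, approach the sinusoids with exponent $f/|f|$ as $f\to\infty$ in any closed subsector of the upper half-plane. Integrating the local rate of growth along rays in $f$, one then finds
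$$\log(\text{amplitude at }q(f))=\operatorname{Re}H(f)+o(\Lambda),\qquad H(f)=\frac{cf^{d+1}}{d+1}+\frac{tf^2}2-yf.\tag{5.2}$$

**Proposition 5.3.** *If some limit in Lemma 5.2 has a nonreal exponent, then $\chi$ oscillates on the corresponding branch, and $d\le3$.*

*Proof.* Nonreal roots of (5.1) are simple. So the given points are of the form $q(f_n)$, and by Lemma 5.1 the limit is a sinusoid.

Fix a closed subsector containing the $f_n$. Let $\delta(f)$ be the distance, on a large fixed square, from the normalized blow-up at $q(f)$ to the sinusoids with exponent $f/|f|$. Solutions of (5.1) with real exponents have a bounded number of zeros, and the nonreal roots are uniformly separated. So Lemmas 5.1 and 5.2 give $\delta_0>0$ with the following property:

> along any sequence $f\to\infty$ with $\delta(f)\le\delta_0$ and amplitudes at least $e^{-C\Lambda}$, one has $\delta(f)\to0$.

Start at $f_n$, move along a circular arc, and then move radially outward. As long as $\delta\le\delta_0$, the logarithm of the amplitude changes by $O(1)$ in each unit step of the blow-up. So the lower bound on the amplitude persists, with a fixed $C$. For large $n$, the continuous function $\delta$ therefore never reaches $\delta_0$, and it tends to $0$. Thus $\chi$ oscillates.

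If $d\ge4$, the numbers $f=re^{\pi i/d}$ and $f=re^{3\pi i/d}$ both lie in the upper half-plane and give the same point $q(f)$. A blow-up cannot approach two sinusoids with different exponents, so $d\le3$. ∎

Put $\Delta(f)=\operatorname{Re}H(f)+y^2/2t$. As $f$ approaches the real axis,
$$t\to-dcf^{d-1},\qquad\frac yt\to\frac{d-1}df,\qquad\Delta\to cf^{d+1}\Big(\frac1{d+1}-\frac1{2d}\Big).\tag{5.3}$$
For $d=3$ and $f\in i\mathbb R$, one has $y=0$, $t=c|f|^2$ and $\Delta=-t^2/4c$. At all these points $\Delta$ and $t$ have opposite signs, and both signs of $t$ occur. Hence an oscillating function violates the Gaussian bound
$$M_\chi(t):=\sup_y|\chi(t,y)|\,e^{y^2/2t}\le\exp\big(o(|t|^{(d+1)/(d-1)})\big),\qquad t\to-\infty.\tag{5.4}$$

Call a function **damped** on a branch if it and its derivatives are at most $\exp(\operatorname{Re}H(f)+o(\Lambda))$ at $q(f)$ and, when $d=2$, obey the bound (4.4) at each time as $cy\to-\infty$. Oscillating functions are damped. Both this property and (5.4) are preserved by linear combinations and derivatives.

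**Proposition 5.4.** *Let $\chi$ be admissible.*

(i) *If $\chi$ violates (5.4), then it oscillates on some branch.*

(ii) *If $\chi$ is smooth, satisfies (2.5), and is not of exponential type at $t=0$, then it oscillates on some branch.*

(iii) *Suppose there is one branch. If a linear space of admissible functions contains one which violates (5.4), then all its elements are damped.*

*Proof.* (i) Let $\lambda=|t|^{1/(d-1)}$. It takes $O(\Lambda)$ steps of length $\lambda^{-2}$ to reach time $t$. So there are $\delta>0$ and $t_n\to-\infty$ with
$$M_\chi(t_n)\ge1,\qquad M_\chi(t_n)\ge e^\delta M_\chi(t_n+\lambda^{-2}).$$
By (a), the supremum $M_\chi(t_n)$ is attained at some $y_n=O(\lambda^d)$. A limit $\chi_\infty$ of the blow-ups there satisfies
$$|\chi_\infty(0,\eta)|\le|\chi_\infty(0,0)|\,e^{-u\eta},\qquad u=\hat y/\hat t.$$
If its exponents were real, it would be a multiple of $1/e_u$. Between the times $t_n$ and $t_n+\lambda^{-2}$, at $y=y_n$, the function $|\chi|$ would then gain the factor $e^{u^2/2}$ and the weight would lose the same factor. This contradicts the choice of $t_n$. So Proposition 5.3 applies.

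(ii) Suppose $\chi$ does not oscillate, so that (5.4) holds. Write $\chi(0,i\eta)$ as the heat integral of $\chi(-\tau,\cdot)$. This gives
$$\log|\chi(0,i\eta)|\le\eta^2/2\tau+o(\tau^{(d+1)/(d-1)}).$$
Taking for $\tau$ a large multiple of $|\eta|^{1-1/d}$, we get the upper bound $o(|\eta|^{1+1/d})$.

The same bound holds on the real axis. Otherwise a growing fast mode would dominate. A real one would violate (2.5), and a conjugate pair would make $\chi$ oscillate by Proposition 5.3.

Since $1+1/d<2$, the Phragmén–Lindelöf principle extends the bound to all directions. Thus no growing fast mode is present in any sector, and $\chi(0,\cdot)$ is of exponential type.

(iii) The elements satisfying (5.4) form a proper subspace. The other elements span the whole space, and they oscillate by (i). ∎

*Proof of Theorem 1.4.* By Proposition 3.2 and time reversal, we may assume that the right factor $\phi$ is a multiple of a limit of boundary functions. It then satisfies (2.5) and has no multiple zeros. Integration by parts gives $X\phi=S'(w)\phi$, so $\phi$ is admissible with $d=\deg S-1$. This equation has only fast modes, so $\phi$ is not of exponential type. Propositions 5.4 and 5.3 give $d\le3$. ∎

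The next two lemmas will determine the contours. When it converges for large $t$, the transform
$$\hat\chi(w)=\int_{\mathbb R}\chi(t,y)\,e_w(t,y)\,dy$$
does not depend on $t$. It turns the operator $w$ into multiplication by $w$, and $X$ into $d/dw$. Its inverse is $\chi=\frac1{2\pi i}\int\hat\chi(w)e_w^{-1}dw$, along a vertical line.

**Lemma 5.5.** *Let $d=2$ and $c>0$, or $d=3$ and $c<0$. Let $S$ be a real polynomial with leading term $cw^{d+1}/(d+1)$. Let $G$ be a real polynomial of degree at most two or, if $d=2$, a cubic with negative leading coefficient. Suppose that $\chi$ is damped and that*
$$\hat\chi=O\big(|w|^C(|e^S|+|e^G|)\big)$$
*in a left half-plane. Then $\hat\chi$ is not asymptotic to a nonzero multiple of $w^\kappa e^G$ in a sector around the negative axis.*

*Proof.* Suppose it is. Take $q=q(f)$ with $\arg f$ close to $\pi$, so that $t>0$ and $\Delta<0$. The phase $G(w)+tw^2/2-wy$ has a real critical point $v<0$ of order $|f|$, with $|v|\le|y/t|+o(|f|)$.

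By (5.3), $t+S''(v)>0$. So on the vertical line through $v$, both $|e^G/e_w|$ and $|e^S/e_w|$ are largest at $v$, and the second is exponentially smaller there. Laplace's method gives
$$\log|\chi(q)|=G(v)+tv^2/2-vy+o(\Lambda)\ge-y^2/2t+o(\Lambda).$$
Since $\Delta<0$, this contradicts damping. ∎

**Lemma 5.6.** *Let $\chi$ satisfy (2.5). Suppose that, for $t\ll0$, it is the imaginary part of a finite sum of absolutely convergent integrals $\int Y(w)e_w^{-1}dw$. Suppose also that, for each $u$ in an open interval, the paths can be placed in the cone $|\operatorname{Im}w|\le\frac34|\operatorname{Re}w-u|$, so that exactly one of them passes through $u$, along the real axis. Then the function $Y$ of that path is real on the interval.*

*Proof.* Let $t\to-\infty$ with $y=ut$. Laplace's method gives, locally uniformly in $u$,
$$\chi=\pm\big(\operatorname{Im}Y(u)+o(1)\big)\sqrt{2\pi/|t|}\ e^{y^2/2|t|}.$$
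By (2.5), $\log|\chi|$ is concave in $y$ wherever $\chi\ne0$. Hence $\operatorname{Im}Y(u)=0$. ∎

## 6. Limits to the Airy and Pearcey kernels

From now on $K$ is an integrable critical local limit. Section 7 treats the case where $A$ has rank two and both pairs $\psi_1,\psi_2$ and $\phi_1,\phi_2$ are free. In this section we treat all other cases. By Proposition 3.2 and time reversal, we may assume that the right factors of $A$ are limits of boundary functions, and that they span a space of dimension at most one over $\mathbb R(w)$.

### 6.1. Reduction to one branch

The right factors generate an $\mathbb R[w]$-module which is the sum of a module $\mathbb R[w]\phi$ and a space of exponential polynomials. For any polynomial $U$, the kernel $\psi\otimes U(w)\chi-U(z)\psi\otimes\chi$ is $z-w$ applied to a kernel of finite rank. Since polynomials act surjectively, so is any product in which one factor is an exponential polynomial. Hence
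$$K=K_1+F,\qquad A_1:=(z-w)K_1=-\psi\otimes\phi,$$
where $F$ has finite rank and its right factors lie in the module. The kernel $B_1=(X^*-X)K_1$ has finite rank.

If $\psi$ or $\phi$ were an exponential polynomial, we could arrange $A_1=0$. Lemma 4.1 with $r=0$ would then contradict (4.3). So Lemma 4.1 applies with $r=1$ and gives a rational function $Q$.

Suppose $Q=O(w)$. Since $X=y-tw$, we have $y\phi\equiv(Q+tw)\phi$. At the time when $Q+tw$ is bounded at infinity, this equation makes $\phi$ of exponential type, contrary to (4.3). Thus $Q\sim cw^d$ with $d\ge2$, and the elements of $M$ satisfy (a) and (b) with the single branch $c$.

**Lemma 6.1.** (i) *One has $d\in\{2,3\}$. The function $\phi$, the rows of $K_1$ and the right factors of $B_1$ are damped.*

(ii) *For some polynomial $V\ne0$, the function $V(z)\psi$ is a finite sum of derivatives of admissible backward solutions. If one of these violates the time-reversed bound (5.4), then there is a polynomial $U\ne0$ such that $U(z)\psi$ and all the functions $U(z)K_1(\cdot,q)$ are damped.*

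*Proof.* (i) By (4.3), one of the right factors of $A$, say $\phi_*$, is not of exponential type. It oscillates by Proposition 5.4(ii). So $d\le3$, and $\phi_*$ violates (5.4).

The right factors of $A$ lie in $\mathcal C_p+w\mathcal C_p$. Hence some element of $\mathcal C_p$ violates (5.4). By Lemma 4.2 and Proposition 5.4(iii), all of $\mathcal C_p$ is damped. Then so are the right factors of $A$, the module they generate, and the rows of $K_1$. Equation (4.1) gives the claim for $B_1$.

(ii) Fix $q$. Let $\mathcal C$ consist of the functions $\ell K$, where $\ell$ is a combination of $y$-derivatives at $q$ which annihilates the right factors $\zeta$ of $F$. These functions equal $\ell K_1$. By Lemma 4.2, applied to both kernels, they are admissible. Now
$$(w^m-z^m)K_1=\sum_{j<m}z^j\psi\otimes w^{m-1-j}\phi.$$
For $m>2\operatorname{rank}F$, some $\ell$ annihilates all $\zeta$ and $w^m\zeta$, but not all of $\phi,\dots,w^{m-1}\phi$. This gives $V(z)\psi\in\mathcal C+z^m\mathcal C$.

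If an element of $\mathcal C$ violates (5.4), then all of $\mathcal C$ is damped, and so is $V(z)\psi$. Each $\ell K_1$ with $\ell\ne0$ is a nonzero polynomial in $z$ applied to $K_1(\cdot,q)$, plus an element of $\mathbb R[z]\psi$. This gives $U$ for the chosen $q$. The identities
$$(\partial_x+\partial_y)K_1=A_1,\qquad(\partial_s+\partial_t)K_1=\tfrac12(\partial_y-\partial_x)A_1\tag{6.1}$$
carry the conclusion to every $q$. ∎

### 6.2. The Pearcey kernel

**Proposition 6.2.** *If $d=3$, then $K$ or its time reversal is $K^{\mathcal P}$ plus a kernel of finite rank.*

*Proof.* Suppose first that $c>0$. Damped functions are then $O(e^{-\kappa t^2})$ as $t\to+\infty$ with $y$ bounded, for some $\kappa>0$.

Suppose that the functions in Lemma 6.1(ii) all satisfy (5.4). Then $V(z)\psi$ is at most $e^{o(s^2)}$ as $s\to+\infty$ with $x$ bounded. The same holds for all left factors of $A_1$ and $B_1$, because inverting $z-f$ by integration preserves such a bound.

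Put $P_1=K_1+g$. By (6.1), $P_1(s+r,x;t+r,y)$ converges as $r\to\infty$. By (4.1) its limit is annihilated by $x-sw-X$, so it is zero, as in Lemma 4.2. Integrating (6.1) now gives $P_1(p,q)=O(e^{-\kappa't^2})$. But the rows of $K_1$ obey the same bound, and $g$ does not.

This contradiction shows that the conclusion of Lemma 6.1(ii) holds. Time reversal changes the sign of $c$. So in all cases we may assume that $c<0$, and that $U(w)\phi$ and all the $U(w)K_1(p,\cdot)$ are damped, for some polynomial $U\ne0$.

At each fixed time, damped functions now decay like $\exp(-\kappa|y|^{4/3})$, so their transforms are entire. Dividing by $U$, we obtain meromorphic transforms $\Phi=\hat\phi$, $\hat K_1$ and $\hat P_1=\hat K_1+e_w(p)$. We have $\Phi'=Q\Phi$. Let $S'$ be the polynomial part of $Q$. Then (4.1) becomes
$$\frac d{dw}\,\frac{\hat K_1}{e_w(p)}=\frac{r(p,w)\,\Phi(w)}{e_w(p)},\tag{6.2}$$
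where $r(p,\cdot)$ lies in a fixed finite-dimensional space of rational functions.

The right side of (6.2) decays along the four half-axes. Along $\pm i\mathbb R$, the function $\hat P_1$ decays faster than any Gaussian, since its transform can be computed at any time. Along $\pm\mathbb R$, the function $\hat K_1/e_w$ tends to a constant. This constant is zero by Lemma 5.5 and its mirror image.

Define $h=e^{-S}\hat P_1$ in the two vertical quadrants bounded by $\Gamma_\times$, and $h=e^{-S}\hat K_1$ in the two horizontal ones. Integrating (6.2) from infinity shows that $h$ has polynomial growth. Its jump across $\Gamma_\times$ is $e^{-S}e_w(p)$. Therefore
$$h(w)-\frac1{2\pi i}\int_{\Gamma_\times}\frac{e^{-S(z)}e_z(p)}{w-z}\,dz$$
is rational, and it lies in a finite-dimensional space independent of $p$. Inverting the transform, and noting that $\ker U(w)$ is finite-dimensional, gives (1.4) up to finite rank. ∎

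### 6.3. The Airy kernel

The following lemma is stated for vectors, since it will be used again in Section 7.

**Lemma 6.3.** *Let $d=2$, and let $c>0$ be a branch. Consider a kernel $K$ satisfying (4.1), with $A=-\vec\psi\,\vec\phi$ and $B$ of finite rank. Suppose that*

- *$\vec\phi$ and the rows are damped on this branch, and their transforms exist in a left half-plane;*
- *$\hat\phi=O(|w|^C|e^S|)$ there, for a real cubic $S$ with leading term $cw^3/3$;*
- *the left factors of $A$ and $B$ grow at most exponentially as $x\to-\infty$.*

*Then, for $\operatorname{Re}w\ll0$,*
$$\hat K(p,w)=-\Big(\int_0^\infty\vec\psi(s,x-r)\,e^{wr}\,dr\Big)\,\hat\phi(w).\tag{6.3}$$

*Proof.* We have $\partial_x(\hat K/e_w)=-\vec\psi\hat\phi/e_w$. So the two sides of (6.3) differ by $\gamma(w)e_w(p)$, where $\gamma(w)$ is the limit of $\hat K/e_w$ as $x\to-\infty$. By (4.1),
$$\partial_w(\hat K/e_w)=-(\hat B+s\hat A)/e_w,$$
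which tends to $0$ as $x\to-\infty$. So $\gamma$ does not depend on $w$, and it vanishes by Lemma 5.5. ∎

**Proposition 6.4.** *If $d=2$, then $K$ or its reflection is $K^{\mathcal A}$ plus a kernel of finite rank.*

*Proof.* After a reflection, $c>0$. By (2.5), $\phi_*$ contains no growing fast mode at $+\infty$. Hence neither do the elements of $M$, nor, by (4.1), the rows. So the transforms of $\phi$, $\phi_*$ and the rows exist in a left half-plane. Put $\Phi=\hat\phi$, so that $\Phi'=Q\Phi$. Lemma 6.3 applies to $K_1$.

*The function $\Phi$.* The transform $\hat\phi_*$ is a real rational multiple of $\Phi$. We have $\phi_*=\frac1\pi\operatorname{Im}\int\hat\phi_*e_w^{-1}dw$, along a path from $-L$ to $e^{\pi i/5}\infty$ which passes above the singularities. By Lemma 5.6, the continuation of $\Phi$ is real on the far positive axis. So $\Phi$ is single-valued near infinity, and $\Phi=Re^S$ as in (1.3).

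*The function $\psi$.* Suppose that, at some large time $s$, the function $\psi$ had only slow modes at $-\infty$. Then the integral in (6.3) would be bounded on a line $\operatorname{Re}w=-L$, with $L$ independent of $s$. The inverse transform would stay bounded as $t\downarrow s$. This is absurd, since $K_1$ contains $-g$.

So for large $s$ one of the functions in Lemma 6.1(ii) contains the conjugate fast modes. By the time reversal of (4.4), they dominate its slow modes. That function oscillates, and hence $U(z)\psi$ is damped for some $U\ne0$.

For $s\ll0$, the function $U(z)\psi$ therefore has no slow modes at $-\infty$. The solutions of its differential equation with this property form a space of dimension two. Let $\Gamma$ run from $+\infty$ to $L$, and then outside a large disc to $e^{2\pi i/3}\infty$. The functions
$$\frac1\pi\operatorname{Im}\Big(\gamma\int_\Gamma U(z)\Phi(z)^{-1}e_z\,dz\Big),\qquad\gamma\in\mathbb C,$$
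solve the same equation. They are $O(e^{Lx})$ for $s\ll0$, as one sees by making $\Gamma$ vertical. By the saddle point method they are nonzero for $\gamma\neq0$. So they fill the two-dimensional space.

Hence $\psi=\frac1\pi\operatorname{Im}(\gamma\int_\Gamma\Phi^{-1}e_z\,dz)$ for some $\gamma$, up to an exponential polynomial. The exponential polynomial contributes a smooth kernel of finite rank to (6.3), and we discard it.

*The constant $\gamma$.* Formula (6.3) now expresses $\hat K_1/\Phi$ as a Cauchy integral, with kernel $1/(w-z)$, over the vertical version of $\Gamma$ and its conjugate. Bend $\Gamma$ back to the direction $2\pi/3$. For $w$ high on a vertical line this crosses the pole, and
$$\hat K_1=-\gamma e_w(p)+O(\Phi(w)/w).$$
The remainder continues, with the same bound, to $\frac\pi3\le\arg w\le\frac{7\pi}{12}$. Its inverse transform is therefore entire. So, for $t>s$,
$$K_1(p,q)=-\frac1\pi\operatorname{Im}\Big(\gamma\int_0^{i\infty}\frac{e_w(p)}{e_w(q)}\,dw\Big)+\text{an entire function of }q.\tag{6.4}$$
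This has the singularity of $-g$ only if $\gamma=1$. The real parts of the two contours then cancel, and (6.3) becomes (1.3). ∎

## 7. Limit to the tacnode kernel

It remains to treat Proposition 3.2(ii) with both pairs free. Absorb $m_i$ into $\psi_i$. Lemma 4.1 gives a rational $2\times2$ matrix $Q$. We first find its form, by returning to the finite model.

### 7.1. The matrix $Q$

**Proposition 7.1.** *The finite poles of $Q$ are real and simple, and*
$$Q(w)=\operatorname{diag}(c_1,c_2)\,w^2+O(w),\qquad c_1\le0\le c_2.$$
*Moreover, $U(w)X\vec\phi=(UQ)(w)\vec\phi$ holds exactly, for some polynomial $U\ne0$ with real zeros.*

*Proof.* **Step 1: choice of times.** By (4.2), each $\phi_i$ solves a differential equation in $y$ whose leading coefficient is a nonzero polynomial in $t$. So $\vec\phi$ is analytic in $t$ on finitely many open intervals, whose closures cover $\mathbb R$.

A relation $U_1(w)\phi_1+U_2(w)\phi_2=0$ at one time of such an interval holds on its closure. Relations on adjacent intervals are proportional, by (4.3) at the common endpoint. Since there is no relation valid at all times, there is a time $t$ at which there is none.

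Choose $s$ similarly for $\vec\psi$. For the rest of the proof, all functions are restricted to these times. Let $V=\operatorname{span}(\phi_1,\phi_2)$ and $V^*=\operatorname{span}(\psi_1,\psi_2)$.

**Step 2: a positive representation of $B$.** Write
$$\phi_\theta=\cos\alpha_\theta\,\phi_{b_1}+\sin\alpha_\theta\,\xi_\theta,\qquad\psi_\theta=\cos(\beta_*-\beta_\theta)\,\psi_{b_N}+\sin(\beta_*-\beta_\theta)\,\zeta_\theta.$$
Then $W(\phi_{b_1},\xi_\theta)$ and $W(\psi_{b_N},\zeta_\theta)$ are positive, and $\|\xi_\theta\|_0=\|\zeta_\theta\|_0=1$. By Lemma 3.1 these functions are precompact.

The weights $T\epsilon_\theta m_\theta\sin\alpha_\theta\sin(\beta_*-\beta_\theta)$ are nonnegative and have bounded sum, as in Proposition 3.2. So (2.2) gives
$$B=\int\zeta\otimes\xi\,d\mu+\psi_2\otimes(\cdots)+(\cdots)\otimes\phi_1.\tag{7.1}$$
Here $\mu$ is a finite positive measure on the compact set of limits $(\phi,\psi,\xi,\zeta,u,\epsilon)$ of the data of endpoints, with $u\in[-\infty,\infty]$.

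**Step 3: the possible limits.** The functional $W(\phi_{b_1},\xi_\theta,\phi_{b_N},\cdot)$ is a multiple of $W(\phi_{b_1},\phi_{b_N},\phi_\theta,\cdot)$. The pairs $\{b_1,b_N\}$ and $\{\theta,k\}$ alternate exactly when $\theta$ and $k$ lie on opposite sides. By (2.1) and Lemma 2.2(ii), the functional takes opposite signs on the two functions $w\phi_\theta\mp X\phi_\theta/T$. In the limit,
$$W(\phi_1,\xi,\phi_2,w\phi)=0\quad\text{identically}.\tag{7.2}$$
Since $\phi_1,\phi_2$ are free, this implies:
$$\text{if }\phi\notin V,\text{ then }(w-v)\phi\in V\text{ for some real }v,\text{ and }\phi\notin\mathbb R[w]V.\tag{7.3}$$

*Finite velocity.* We claim that $\phi\notin V$ and $(w-u)\phi\in V$. The angles on the opposite side fill an interval of length bounded away from $\pi$. So the $\nu_k$ in (2.3) have bounded sum, and
$$(w-u)\phi=\epsilon\int\tilde\phi\,d\nu,$$
where $\nu$ is a positive measure on limits $\tilde\phi$ from the opposite side.

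Suppose $\phi\in V$, and choose $i$ with $\phi_i$ not proportional to $\phi$. Represent $\phi\wedge w\phi$ by Lemma 2.2(ii), using the side of $\theta$. By (2.1), $W(\phi,w\phi,\phi_i,\tilde\phi)$ has one sign for all $\tilde\phi$. Its integral against $\nu$ is zero. So almost every $\tilde\phi$ lies in $V+wV$, and hence in $V$ by (7.3). Then $w\phi\in V$, which is impossible. Thus $\phi\notin V$.

Similarly, $W(\phi_1,\phi_2,\phi,\tilde\phi)$ has one sign, and its integral vanishes by (7.2). So almost every $\tilde\phi$ equals $a\phi+\phi_0$ with $\phi_0\in V$. If $a\ne0$, then (7.3) for both $\phi$ and $\tilde\phi$ forces $\phi_0=0$. But limits from opposite sides can be proportional only if they are multiples of $\phi_1$ or $\phi_2$. So $a=0$, and the claim follows. By time reversal, also $\psi\notin V^*$ and $(z-u)\psi\in V^*$.

*Infinite velocity.* Divide (2.3) by $u_\theta$. If $\theta/T\to-\infty$, then $\phi$ lies in the positive cone spanned by the opposite side. Comparing angles, $\phi=\phi_2$. Likewise $\psi$ is a multiple of $\psi_2$. Thus $\xi\in V$, and the analogue of (7.2) gives $\zeta\in V^*+\mathbb Rz\psi_2$.

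If $\theta/T\to+\infty$, then $-\phi$ lies in that cone, so $\phi$ and $\psi$ are multiples of $\phi_1$ and $\psi_1$. Then $\zeta\in V^*$, with a positive coefficient of $\psi_1$. By (7.2), $\xi\in V+\kappa\,w\phi_1$ for some real $\kappa$. In fact $\kappa\ge0$, because
$$W(\phi_1,\xi,\phi_2,w\phi_2)\ge0,\qquad W(\phi_1,w\phi_1,\phi_2,w\phi_2)\ge0,$$
and the second Wronskian is not identically zero. Both inequalities follow from (2.1) and Lemma 2.2(ii). For the first, represent $\phi_2\wedge w\phi_2$ by the side opposite to $\theta$. For the second, use the starting points for $\phi_1$ and the targets for $\phi_2$.

**Step 4: finitely many velocities.** Let $k$ be odd and larger than the rank of $B$. Apply to (7.1) the derivatives of orders $0,\dots,k$ at $p$ and at $q$, modulo those of $\psi_2$ and $\phi_1$. The resulting $k\times k$ matrix is singular. By the Cauchy–Binet formula,
$$\int W(\psi_2,\zeta_1,\dots,\zeta_k)(p)\ W(\phi_1,\xi_1,\dots,\xi_k)(q)\ d\mu^{\otimes k}=0.$$
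The integrand has one sign, by Lemma 2.1. Indeed, the signs of the factors $\sin(\beta_*-\beta_\theta)$ are exactly those needed to move $\psi_{b_N}$ to its place in the order. So the integrand vanishes on the support.

On the other hand, take $k$ points with distinct finite velocities. By Step 3 they give eigenvectors with distinct eigenvalues, modulo $\mathbb R[w]V$ and modulo $\mathbb R[z]V^*$. So neither Wronskian vanishes identically. Hence $u$ takes finitely many values on the support of $\mu$.

**Step 5: conclusion.** Write $\xi\equiv\sum_j\xi^{(j)}(w)\phi_j$ and $\zeta\equiv\sum_i\zeta^{(i)}(z)\psi_i$. Comparing (7.1) with (4.2) gives, for some function $h$,
$$-\frac{Q_{1j}(z)-Q_{1j}(w)}{z-w}=\int\zeta^{(1)}(z)\,\xi^{(j)}(w)\,d\mu+\delta_{1j}h(z).$$
As a function of $w$, the right side has only simple real poles. For $j=2$ it is bounded at infinity. For $j=1$ it is $O(w)$, with a nonnegative coefficient of $w$. This proves the claims for the first row of $Q$. Reflecting space gives the second row.

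Finally, let $U$ have a simple zero at each of the finite velocities which occur. By (7.1) and its reflected version, $U(w)$ maps the right factors of $B$ into $\mathbb R[w]V$. By (4.1) it does the same to $X\phi_i$. So the exponential polynomial $UX\vec\phi-(UQ)\vec\phi$ vanishes at time $t$, and hence at all times. ∎

**Lemma 7.2.** *The numbers $c_1,c_2$ are not both zero. The elements of $M$ satisfy (a) and (b), with $d=2$ and the nonzero $c_i$ as branches.*

*Proof.* Suppose $Q=O(w)$. For $t\ll0$, the modes of $\vec\phi$ are slow or Gaussian, and the Gaussian ones decay along the imaginary axis. So at a fixed time $t_0\ll0$, the integral
$$\int_0^{i\infty}\vec\phi(t_0,y)\,e_w(t_0,y)\,dy$$
converges for large $\operatorname{Im}w$. Call it $Y(w)$. It solves $Y'=QY+r(w)e^{-w^2t_0/2}$, where $r$ is rational with real poles, by the last statement of Proposition 7.1. So $Y$ continues to the real axis, away from the poles, with at most Gaussian growth.

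Laplace inversion and uniqueness for the heat equation along the imaginary axis give
$$\vec\phi=\pm\frac1\pi\operatorname{Im}\int Ye_w^{-1}\,dw$$
for $t<t_0$, along a horizontal line. By Lemma 5.6, $Y$ is real between the poles. Its singularities are regular, so it is meromorphic. Then $\vec\phi$ is a finite sum of residues for $t\ll0$, contrary to (4.3).

Thus $c_1\ne c_2$, and the system $Y'=QY$ has formal solutions of size $w^{\kappa_i}e^{S_i}$, where $S_i=c_iw^3/3+\cdots$ are real polynomials. Elimination gives (b). If $c_1c_2\ne0$, then (a) follows.

Suppose, say, $c_1=0$. A translation of space and time makes $S_1$ constant. Each $\chi\in M$ is then annihilated by an operator $L_2X^2+L_1X+L_0$, with $\deg L_1=\deg L_2+2>\deg L_0$. At $t=0$ this shows that $\chi$ has order at most $3/2$ and finite type. The Taylor series in $t$ gives a solution $\tilde\chi$ which satisfies (a) and the same equation.

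The difference $D=\chi-\tilde\chi$ vanishes to infinite order at $t=0$. By the equation, the vector $(|t|^{j/2}\partial_y^jD(t,0))_{j\le\deg L_1}$ solves a linear system in $t$ with coefficients $O(1/|t|)$ near $0$. A nonzero solution of such a system vanishes to finite order at most. So $D=0$. ∎

### 7.2. The Stokes data

We recall three facts on the system $Y'=QY$ at infinity [22].

- Every solution is $O(|w|^C(|e^{S_1}|+|e^{S_2}|))$.
- Each ray $\arg w\in\frac\pi3\mathbb Z$ has a *recessive* solution, unique up to a factor. It behaves like the smaller of the two formal solutions, and keeps this behavior in the open half-plane centered on the ray.
- The recessive solutions of adjacent rays are independent.

On the rays $\pm\frac\pi3$ and $\pi$ the smaller exponential is $e^{S_2}$. On the other three it is $e^{S_1}$.

**Proposition 7.3.** *One has $c_1<0<c_2$, and $\vec\phi$ and the rows are damped on both branches. The transform $\hat\phi$ is entire, and $\hat\phi=Y_1+Y_2$, where*
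$$Y=(Y_1,Y_2)=\mathcal R\Psi$$
*solves $Y'=QY$ and $\mathcal R$ is an invertible rational matrix.*

*Proof.* By (4.3) and Proposition 5.4(ii), some $\phi_i$ oscillates. After a reflection, it does so on the branch $c_2>0$. By (2.5), the $\phi_i$ contain no growing real fast mode at either end. So neither do the elements of $M$ or of $\mathcal C_p$.

Take $t\ll0$. Since $\phi_i\in\mathcal C_p+w\mathcal C_p$, some $\chi_0\in\mathcal C_p$ contains the conjugate fast modes at $-\infty$. By (4.4) they dominate, so $\chi_0$ oscillates. For any $\chi\in\mathcal C_p$, the same holds for $\chi+\kappa\chi_0$, for all but one value of $\kappa$. Thus $\mathcal C_p$ and $\vec\phi$ are damped on the branch $c_2$.

At $+\infty$, the rate of exponential growth is bounded for large $t$. So $\hat\phi$ exists in a left half-plane, and $\hat\phi'=Q\hat\phi$. By Lemma 5.5 with $G=S_1$, it is recessive on the ray $\pi$.

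Continue it to the upper half-plane and write $\hat\phi=Y_1+Y_2$, with $Y_1$ recessive on the ray $\frac{2\pi}3$ and $Y_2$ recessive on the ray $\frac\pi3$. For large $t$,
$$\vec\phi=\frac1\pi\operatorname{Im}\Big(\int_{-L}^{-L+i\infty}Y_1e_w^{-1}dw+\int_{-L}^{e^{\pi i/5}\infty}Y_2e_w^{-1}dw\Big).\tag{7.4}$$
The second integral is entire. If $c_1<0$, we turn the first path to the direction $\frac{4\pi}5$, and (7.4) holds for all $t$. If $c_1=0$, then $Y_1=0$. Indeed, otherwise the high derivatives of the first term would be unbounded near the point $q$ at which $e^{S_1(w)}/e_w(q)$ is constant.

In both cases Lemma 5.6 shows that $Y_2$ is real between the poles of $Q$. These poles are real and simple, so $Y_2$ is real and meromorphic in $\mathbb C$. It is recessive on both rays $\pm\frac\pi3$.

If $Y_1=0$, then $\hat\phi=Y_2$ is recessive on three rays, and $\hat\phi\,e^{-S_2}$ has polynomial growth everywhere. It is then rational, contrary to the freeness of $\phi_1,\phi_2$. Hence $Y_1\ne0$ and $c_1<0$.

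Take $t\ll0$ and $y\to+\infty$. The saddle point of the first integral in (7.4) produces the conjugate fast modes of the branch $c_1$, and all other contributions are $O(e^{Ly})$. So some $\phi_i$ oscillates on this branch as well. As before, $\vec\phi$ and the rows are damped on it. Therefore $\hat\phi$ is entire. By the mirror image of Lemma 5.5, it is recessive on the ray $0$.

It follows that $Y_1=\hat\phi-Y_2$ is real and meromorphic, and recessive on both rays $\pm\frac{2\pi}3$. Also $Y_2\ne0$, since the rays $\frac{2\pi}3$ and $\pi$ are adjacent.

The three matrices $(Y_1+Y_2,Y_2)$, $(Y_1,Y_2)$ and $(Y_1,Y_1+Y_2)$ are thus $O(|w|^C)\operatorname{diag}(e^{S_1},e^{S_2})$ in the three regions used to define $\Psi$. So $\mathcal R=Y\Psi^{-1}$ is meromorphic with polynomial growth. It is therefore rational. ∎

*Proof of Theorem 1.2.* By Propositions 6.2 and 6.4, only the case of this section remains. Apply Proposition 7.3 after reversing time. This gives
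$$\vec\psi=\frac1{2\pi i}\int\hat\psi(z)\,e_z\,dz$$
for $s\ll0$, along a vertical line, where $\hat\psi$ is entire and $\hat\psi'=-\hat\psi Q$. Hence $\hat\psi=(\gamma_1,\gamma_2)Y^{-1}$, with constants $\gamma_1,\gamma_2$.

In a left half-plane, $\hat\phi=O(|w|^C|e^{S_2}|)$. This holds because $\hat\phi$ is recessive on the ray $\pi$, and $|e^{S_1}|\le|e^{S_2}|$ near the boundary of that half-plane. So Lemma 6.3 and its mirror image give
$$\hat K(p,w)=\frac1{2\pi i}\int\frac{(\gamma_1,\gamma_2)\,Y(z)^{-1}Y(w)\binom11}{w-z}\,e_z(p)\,dz,\tag{7.5}$$
both for $w$ far to the left and for $w$ far to the right of the line of integration. Since $\hat K$ is entire, the residue at $z=w$ vanishes. Thus $\gamma_1+\gamma_2=0$.

The first row of $Y^{-1}$ is $O(|z|^C|e^{-S_1}|)$ for $|\arg z|\le\frac{2\pi}3$. The second row is $O(|z|^C|e^{-S_2}|)$ for $|\arg z|\ge\frac\pi3$. Bend their contours to the directions $\pm\frac\pi3$ and $\pm\frac{2\pi}3$, respectively. For $w$ high on a vertical line on the left, only the second contour crosses the pole. This gives
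$$\hat K=-\gamma_2e_w(p)+O(1/w)\,Y_1+O(1/w)\,Y_2.$$
Turning the $w$-path to the directions $\frac{7\pi}{12}$ and $\frac{5\pi}{12}$ shows that the last two terms have entire inverse transforms. As in (6.4), the singularity of $K$ forces $\gamma_2=1$, and so $\gamma_1=-1$.

Thus $K$ is given by (1.5), with $\mathcal R\Psi$ in place of $\Psi$. Finally,
$$\frac{\mathcal R(z)^{-1}\mathcal R(w)-I}{w-z}$$
is a finite sum of products of a rational function of $z$ and a rational function of $w$. So $K-K^{\mathcal T}$ has finite rank. ∎

## References

1. M. Adler, J. Delépine, P. van Moerbeke and P. Vanhaecke, A PDE for non-intersecting Brownian motions and applications, *Adv. Math.* 226 (2011).
2. M. Adler, P. L. Ferrari and P. van Moerbeke, Airy processes with wanderers and new universality classes, *Ann. Probab.* 38 (2010), 714–769.
3. M. Adler, P. L. Ferrari and P. van Moerbeke, Nonintersecting random walks in the neighborhood of a symmetric tacnode, *Ann. Probab.* 41 (2013).
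4. A. Aggarwal and J. Huang, Strong characterization for the Airy line ensemble, arXiv:2308.11908.
5. S. Angenent, The zero set of a solution of a parabolic equation, *J. Reine Angew. Math.* 390 (1988), 79–96.
6. K. Astala, E. Duse, I. Prause and X. Zhong, Dimer models and conformal structures, arXiv:2004.02599.
7. A. Borodin and S. Péché, Airy kernel with two sets of parameters in directed percolation and random matrix theory, *J. Stat. Phys.* 132 (2008), 275–290.
8. R. Buckingham and K. Liechty, The $k$-tacnode process, arXiv:1709.07141.
9. I. Corwin and A. Hammond, Brownian Gibbs property for Airy line ensembles, *Invent. Math.* 195 (2014), 441–508.
10. E. Daems and A. B. J. Kuijlaars, Multiple orthogonal polynomials of mixed type and non-intersecting Brownian motions, *J. Approx. Theory* 146 (2007).
11. S. Delvaux, The tacnode kernel: equality of Riemann–Hilbert and Airy resolvent formulas, arXiv:1211.4845.
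12. S. Delvaux, A. B. J. Kuijlaars and L. Zhang, Critical behavior of nonintersecting Brownian motions at a tacnode, *Comm. Pure Appl. Math.* 64 (2011).
13. E. Dimitrov, Airy wanderer line ensembles, arXiv:2408.08445.
14. P. L. Ferrari and B. Vető, Non-colliding Brownian bridges and the asymmetric tacnode process, *Electron. J. Probab.* 17 (2012).
15. A. S. Fokas, A. R. Its, A. A. Kapaev and V. Yu. Novokshenov, *Painlevé Transcendents: The Riemann–Hilbert Approach*, Amer. Math. Soc., 2006.
16. A. R. Its, A. G. Izergin, V. E. Korepin and N. A. Slavnov, Differential equations for quantum correlation functions, *Internat. J. Modern Phys. B* 4 (1990).
17. K. Johansson, Non-colliding Brownian motions and the extended tacnode process, *Comm. Math. Phys.* 319 (2013), 231–267.
18. S. Karlin, *Total Positivity*, Stanford Univ. Press, 1968.
19. K. Liechty and D. Wang, Two Lax systems for the Painlevé II equation, and two related kernels in random matrix theory, arXiv:1601.01603.
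20. M. Prähofer and H. Spohn, Scale invariance of the PNG droplet and the Airy process, *J. Stat. Phys.* 108 (2002).
21. C. A. Tracy and H. Widom, The Pearcey process, *Comm. Math. Phys.* 263 (2006).
22. W. Wasow, *Asymptotic Expansions for Ordinary Differential Equations*, Interscience, 1965.
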